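\documentclass[12pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\SD}{\mathrm{SD}}
\newcommand{\DoF}{\mathrm{DoF}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}

\title{Sum-Difference Exponents via Alignment:\\ A Proof of Tao's Rational Complexity Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the sum-difference exponent $\SD(R;s)$ of the arithmetic Kakeya problem. This is the largest factor by which the entropy of $X+sY$ can exceed the entropies of the projections $X+rY$, $r\in R$. For $R=\{0,1,\infty,r_1,\ldots,r_k\}$, Tao placed the gap $2-\SD(R;s)$ between constant multiples of $1/D^{k+1}$ and $\log(2+D)/D$, where $D$ is the \emph{rational complexity} of $s$ relative to $R$. He conjectured that the true order is $1/D$. We prove this conjecture for every $k$. We treat the problem as one of \emph{aligning} two signals at several eavesdroppers while keeping them \emph{separable} at a legitimate receiver. The converse masks every wire of a linear network with a jamming signal and bounds the leakage by the size of the network. It then processes about $D^{k+1}$ independent signals together, at a cost of order $D$ per signal. The achievable scheme is a monomial constellation at a suitably chosen scale. The same tools show that a fully connected Gaussian interference channel with $K\ge3$ users and rational gains has $\frac K2-\Theta(1/D)$ degrees of freedom, where $D$ is the smallest complexity of a direct gain relative to the cross gains.
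\end{abstract}

\section{Introduction}

We ask how large one linear projection of a pair of discrete random variables can be when several other projections are small. Bourgain \cite{bourgain} connected this question to the dimension of Kakeya sets. In its entropy form \cite{green_ruzsa}, one seeks the least constant $\SD(R;s)$ such that
\begin{equation}
H(X+sY)\le \SD(R;s)\max_{r\in R}H(X+rY) \label{eqn:sd}
\end{equation}
for all pairs $(X,Y)$, where $X+\infty Y$ stands for $Y$. Any two projections determine the pair, so $2$ is a trivial upper bound. For $s=-1$, Katz and Tao obtained $\frac{11}{6}$ with three slopes and $\frac74$ with four \cite{kt99}, and $1.675\ldots$ with an unbounded number \cite{kt02}. The arithmetic Kakeya conjecture asserts that the infimum over $R$ is $1$. Lower bounds for particular slopes have come from explicit constructions \cite{lemm} and from computer search \cite{ggtw}.

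Tao \cite{tao25} studied the regime in which the number of slopes is fixed and the slopes themselves are arbitrary. He identified the governing parameter as the rational complexity $D$. It is the least integer for which $s$ is a ratio of two integer polynomials in the slopes, of degree at most $D$ and with coefficients at most $2^D$ in magnitude. For $R=\{0,1,\infty,r_1,\ldots,r_k\}$ he proved
\begin{equation}
2-\frac{C_k\log(2+D)}{D}\le \SD(R;s)\le 2-\frac{c_k}{D^{k+1}}. \label{eqn:tao}
\end{equation}
For $k=0$ he showed that the gap to $2$ has exact order $1/D$, and he tentatively conjectured the same for all $k$. To our knowledge, neither side of \eqref{eqn:tao} has been improved for $k\ge1$. In this paper we improve both sides to order $1/D$, which proves the conjecture.

The problem has an analogue in physical layer security. Think of $X$ as a message signal, $Y$ as a jamming signal, the slopes in $R$ as eavesdroppers, and $s$ as a legitimate receiver. An exponent close to $2$ means that the two signals align at each eavesdropper and can be separated by the legitimate receiver. Xie and Ulukus \cite{xie_ulukus} determined the secure degrees of freedom (d.o.f.) of several Gaussian networks by creating this situation with real interference alignment \cite{motahari}. In the proof of their secrecy penalty lemma, they perturb every channel input by independent Gaussian noise. They then reconstruct the outputs from the perturbed inputs, paying only the entropy of a linear combination of the noises. Our converse has a similar reconstruction step, with two differences. The perturbations are independent copies of the signal under study, and the step is repeated at every node of a multi-hop linear network.

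This gives a converse whose strength depends on the size of a network that multiplies a signal by $s$. Expanding the polynomials term by term takes about $D^{k+1}$ operations, which corresponds to the upper bound in \eqref{eqn:tao}. Since a typical polynomial of complexity $D$ takes about $D^{k+1}$ bits to describe, little can be saved for a single signal. We therefore process about $D^{k+1}$ independent signals at once. We also allow each output to be corrupted by the earlier inputs, because the chain rule removes such interference. Two changes of variable and one fast polynomial multiplication \cite{toom} then suffice, at a cost of $O(D)$ per signal. Savings from computing many instances together are known in circuit complexity as mass production \cite{uhlig}. Our use of binary expansions for integer coefficients follows Bukh \cite{bukh}. To pass from dependent to independent signals we use the entropic Balog--Szemer\'edi--Gowers argument of Tao \cite{tao10}.

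For achievability we use constellations spanned by monomials in the slopes, as in \cite{cadambe_jafar,motahari,tao25}. The only addition is a doubling estimate for the logarithm of the constellation size. It lets us find a good scale within a single dyadic range, which removes the logarithm in \eqref{eqn:tao}.

We next turn to the fully connected $K$-user Gaussian interference channel. It has at most $\frac K2$ d.o.f.\ \cite{host_madsen}, and this value is attained for almost all gains \cite{motahari}. Etkin and Ordentlich \cite{etkin} proved that rational gains cause a strict loss when $K\ge3$. Later work gave general formulas as optimizations over input distributions \cite{wu}, and conditions under which there is no loss \cite{stotz,gul}. The explicit bounds on the loss in \cite{etkin,wu} depend on the numerators and denominators of the gains, and do not determine its order for general rational matrices. We show that the loss has order $1/D$ for every rational matrix, with constants depending only on $K$.

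The network lemma also applies to sumsets. In the Appendix we use it to lower the exponent in a problem of Bukh on sums of $n$ dilates from $O(n^2/\log n)$ \cite{bush_zhao} to $O(n^{1+\epsilon})$. This stops short of the exponent $O(n)$ asked for in \cite{bukh}.

\section{System Model and Definitions}

Throughout, $\F$ is a field of characteristic zero; the setting of \cite{tao25} is $\F=\Q$. All discrete random variables have finite support, and logarithms are to base $2$.

\subsection{Rational Complexity}

Let $\br=(r_1,\ldots,r_k)\in\F^k$ and $s\in\F$. Following \cite{tao25}, the rational complexity $D(s;\br)$ is the least positive integer $D$ such that
\begin{equation}
s=\frac{p(\br)}{q(\br)},\qquad q(\br)\ne0,
\end{equation}
for polynomials $p,q$ of total degree at most $D$ with integer coefficients of magnitude at most $2^D$. If there is no such representation, we put $D=\infty$ and $1/D=0$.

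\subsection{Sum-Difference Exponents}

Let $R=\{0,1,\infty,r_1,\ldots,r_k\}$ consist of $k+3$ distinct elements of $\F\cup\{\infty\}$, and let $s\in\F\setminus R$. We define $\SD(R;s)$ as the least constant for which \eqref{eqn:sd} holds for every random pair $(X,Y)$ in $\F^2$. The variables $X$ and $Y$ may be dependent. Any three distinct slopes can be moved to $0,1,\infty$ by a linear change of $(X,Y)$, so this form of $R$ is only a normalization.

\subsection{Interference Channel with Rational Gains}
\label{sec:model_ic}

For $K\ge3$, receiver $i$ observes
\begin{equation}
Y_i=\sum_{j=1}^K h_{ij}X_j+N_i,\qquad i=1,\ldots,K.
\end{equation}
The entries of $\bH=(h_{ij})$ are nonzero rational numbers known to all nodes, and the noises are i.i.d.\ standard Gaussian. Transmitter $i$ maps a uniform message $W_i$, intended for receiver $i$, to a codeword of average power at most $P$. The messages are independent. With $C_\Sigma(P)$ the sum capacity, we put
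\begin{equation}
\DoF(\bH)=\limsup_{P\to\infty}\frac{C_\Sigma(P)}{\frac12\log P}.
\end{equation}

Scaling rows and columns changes the powers and noise variances by constant factors, and so preserves $\DoF(\bH)$ \cite{etkin}. We use such scalings to arrange that
\begin{equation}
h_{1j}=h_{j1}=1\quad(j=2,\ldots,K),\qquad h_{23}=1. \label{eqn:normal}
\end{equation}
These $2K-1$ links form a spanning tree on the transmitters and receivers, so the normalized matrix exists and is unique. Let $\br$ list its remaining $K^2-3K+1$ cross gains. The complexity of the channel is
\begin{equation}
D(\bH)=\min_{1\le i\le K}D(h_{ii};\br).
\end{equation}

\section{General Converse Results}

This section develops the entropy inequality behind both converses. Random variables take values in a vector space over $\F$.

We need two standard facts. First, if $Z$ is independent of the pair $(A,B)$, then \cite{ruzsa,gmt}
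\begin{equation}
H(A-B)+H(Z)\le H(A-Z)+H(Z-B). \label{eqn:triangle}
\end{equation}
Indeed, the right side is at least $H(A-B,A-Z)\ge H(A-B)+H(A-Z|A,B)$. Second, if $Z,A,B$ are independent, then \cite{kv}
\begin{equation}
H(Z+A+B)-H(Z+B)\le H(Z+A)-H(Z), \label{eqn:kv}
\end{equation}
which is the data processing inequality $I(A;Z+A+B)\le I(A;Z+A)$.

The Ruzsa distance is $d(A;B)=H(A'-B')-\frac12H(A)-\frac12H(B)$, where $A',B'$ are independent copies of $A,B$. It is nonnegative and symmetric, and it is unchanged when both arguments are multiplied by the same nonzero scalar. By \eqref{eqn:triangle} it satisfies the triangle inequality.

Fix a random variable $U$, which will serve as the jamming signal, and let $U',U''$ be independent copies. For $\lambda\in\F$, define
\begin{equation}
e(\lambda)=I(U';U-\lambda U')=H(U-\lambda U')-H(U).
\end{equation}
This is the information about $U'$ that leaks through a link of gain $-\lambda$ jammed by $U$. We have $e(0)=0$, and $e(\lambda)=d(U;\lambda U)$ for $\lambda\ne0$. For nonzero $\lambda,\lambda'$,
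\begin{equation}
e(1/\lambda)=e(\lambda),\qquad e(\lambda\lambda')\le e(\lambda)+e(\lambda'),\qquad e(-1)\le2e(1). \label{eqn:rules}
\end{equation}
The first two rules follow from the properties of $d$. For the third, \eqref{eqn:kv} gives $H(U+U')\le H(U+U'-U'')\le H(U)+2e(1)$.

\subsection{Leakage Through a Linear Network}

A \emph{linear network} is a sequence of wires $w_1,\ldots,w_N$. The first $m$ wires are the inputs, and each later wire is a combination
\begin{equation}
w_j=\sum_{i<j}c_{ji}w_i,\qquad c_{ji}\in\F.
\end{equation}
A nonzero $c_{ji}$ is called an edge of weight $c_{ji}$. Certain distinct wires are designated as outputs, so that the network computes a matrix $M$. The \emph{cost} of the network is $\sum_{j,i}e(c_{ji})$.

For a random tuple $A=(A_1,\ldots,A_m)$, define its leakage by
\begin{equation}
\Lambda(A)=I(A;A_1+U_1,\ldots,A_m+U_m),
\end{equation}
where the $U_i$ are i.i.d.\ copies of $U$, independent of $A$. The next lemma says that a network raises the leakage by no more than its cost. Its proof resembles the reconstruction step of \cite[Lemma 1]{xie_ulukus}, applied at each wire.

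\begin{lemma}
\label{lem:network}
If a network of cost $\Gamma$ computes $M$, then $\Lambda(MA)\le\Lambda(A)+\Gamma$ for every random input $A$.
\end{lemma}

\begin{proof}
Feed $A$ to the network, and mask every wire with its own independent copy of $U$, i.e., put $\tilde w_j=w_j+U_j$. The masked outputs are among the $\tilde w_j$, so
\begin{equation}
\Lambda(MA)\le I(A;\tilde w_1,\ldots,\tilde w_N)=\Lambda(A)+\sum_{j>m}I(A;\tilde w_j|\tilde w_1,\ldots,\tilde w_{j-1}).
\end{equation}
For $j>m$,
\begin{align}
I(A;\tilde w_j|\tilde w_1,\ldots,\tilde w_{j-1})
&=H(\tilde w_j|\tilde w_1,\ldots,\tilde w_{j-1})-H(U)\\
&\le H\Big(U_j-\sum_{i<j}c_{ji}U_i\Big)-H(U) \label{eqn:reconstruct}\\
&\le\sum_{i<j}e(c_{ji}), \label{eqn:edges}
\end{align}
where \eqref{eqn:reconstruct} follows by subtracting $\sum_{i<j}c_{ji}\tilde w_i$ and dropping the conditioning, and \eqref{eqn:edges} follows by repeated use of \eqref{eqn:kv}. Summing over $j$ proves the lemma.
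\end{proof}

\subsection{Sharing the Cost Among Many Signals}

To bound $e(\lambda)$, we do not need a network that multiplies each input by $\lambda$ exactly. A triangular matrix with $\lambda$ on the diagonal is enough, and its cost is divided among the inputs.

\begin{lemma}
\label{lem:share}
Let $M$ be an $m\times m$ lower triangular matrix whose diagonal entries all equal $\lambda$. If a network of cost $\Gamma$ computes $M$, then
\begin{equation}
e(\lambda)\le e(1)+\frac{\Gamma}{m}.
\end{equation}
\end{lemma}

\begin{proof}
Let $A_1,\ldots,A_m$ be i.i.d.\ copies of $-U$, so that $\Lambda(A)=me(1)$. Put $Z_i=(MA)_i+U_i$. By the chain rule,
\begin{align}
\Lambda(MA)=I(A;Z_1,\ldots,Z_m)&\ge\sum_{i=1}^m I(A_i;Z_i|A_1,\ldots,A_{i-1})\\
&=\sum_{i=1}^m I(A_i;\lambda A_i+U_i)=me(\lambda).
\end{align}
Now apply Lemma~\ref{lem:network}.
\end{proof}

Copying, doubling and adding multiply a wire by a nonzero integer $a$ with $O(\log(2|a|))$ edges of weight $\pm1$. Lemma~\ref{lem:share} with $m=1$, together with \eqref{eqn:rules}, therefore recovers the known bound (cf.\ \cite{bukh,etkin})
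\begin{equation}
e(a/b)\le C\log(2|ab|)\,e(1) \label{eqn:rational}
\end{equation}
for nonzero integers $a,b$, where $C$ is an absolute constant.

We also need the Toom--Cook multiplication algorithm \cite{toom}. We give the proof because the sizes of the weights affect our cost.

\begin{lemma}
\label{lem:toom}
Let $\epsilon>0$, and let $f(z)$ have degree less than $N$ and coefficients in $\{0,\pm1\}$. The map $G\mapsto fG$, on coefficient lists of polynomials of degree less than $N$, is computed by a network of cost at most $C_\epsilon N^{1+\epsilon}e(1)$.
\end{lemma}

\begin{proof}
Fix an integer $b\ge2$ with $2b-1<b^{1+\epsilon}$. We construct recursively a network of cost at most $T(t,B)e(1)$ for the case in which both degrees are less than $b^t$ and $f$ has integer coefficients of magnitude at most $B$. By \eqref{eqn:rational}, we may take $T(0,B)=O(\log 2B)$.

For $t\ge1$, put $y=z^{b^{t-1}}$ and write $f=\sum_{j<b}f_jy^j$ and $G=\sum_{j<b}G_jy^j$, where $f_j$ and $G_j$ have degree less than $b^{t-1}$. Compute recursively the products
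\begin{equation}
\Big(\sum_{j<b}a^jf_j\Big)\Big(\sum_{j<b}a^jG_j\Big),\qquad a=0,1,\ldots,2b-2.
\end{equation}
Each first factor is a fixed integer polynomial with coefficients of magnitude at most $(2b)^bB$. Lagrange interpolation in $y$, followed by additions, recovers $fG$ from these products. Forming the second factors and recovering $fG$ take $O_b(b^t)$ edges, with weights in a finite set of rationals that depends only on $b$. By \eqref{eqn:rational},
\begin{equation}
T(t,B)\le(2b-1)\,T\big(t-1,(2b)^bB\big)+O_b(b^t).
\end{equation}
Hence $T(t,1)=O_b\big((t+1)(2b-1)^t\big)=O_\epsilon(b^{(1+\epsilon)t})$. Take the least $t$ with $b^t\ge N$.
\end{proof}

\subsection{Complexity Penalty}

We can now prove the main inequality. If $U$ is well aligned with its dilates by $1,r_1,\ldots,r_k$, then its misalignment at any other gain grows at most linearly in the complexity of that gain.

\begin{lemma}
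\label{lem:penalty}
Let $\Delta=\max\{e(1),e(r_1),\ldots,e(r_k)\}$. For every nonzero $s$ of finite complexity,
\begin{equation}
e(s)\le C_k\,D(s;\br)\,\Delta,
\end{equation}
where $C_k$ depends only on $k$.
\end{lemma}

\begin{proof}
Let $D=D(s;\br)$. By \eqref{eqn:rules}, it suffices to show that $e(p(\br))=O_k(D\Delta)$ whenever $p$ has degree at most $D$ and integer coefficients of magnitude at most $2^D$.

Put $n=D+1$ and $\xi=(\xi_0,\ldots,\xi_k)=(2,r_1,\ldots,r_k)$. Expanding the coefficients of $p$ in binary gives
\begin{equation}
p(\br)=f(\xi),
\end{equation}
where $f(z_0,\ldots,z_k)$ has coefficients in $\{0,\pm1\}$ and degree less than $n$ in each variable. By \eqref{eqn:rules} and \eqref{eqn:rational}, $e(\pm\xi_i)=O(\Delta)$ for every $i$.

Regard $m=n^{k+1}$ input wires as the coefficients of a polynomial $F(z_0,\ldots,z_k)$ of degree less than $n$ in each variable. Define
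\begin{equation}
MF=f(z+\xi)F(z)\mod (z_0^n,\ldots,z_k^n).
\end{equation}
Order the monomials by increasing total degree. Then $M$ is lower triangular, and each diagonal entry is the constant term of $f(z+\xi)$, which is $p(\br)$. We compute $M$ in three stages.

\emph{Stage 1: form $G(z)=F(z-\xi)$.} In one variable, Horner's rule translates a polynomial of degree less than $n$ by $c$ using fewer than $n$ multiplications by $z+c$. This takes $O(n^2)$ edges of weights $1$ and $c$. We do this for each of the $k+1$ variables in turn, on each of the $n^k$ lines of coefficients in that direction. The cost is $O_k(n^{k+2}\Delta)$.

\emph{Stage 2: form $f(z)G(z)$.} The product has degree less than $2n$ in each variable. The substitution $z_i=x^{(2n)^i}$ sends such monomials to distinct powers of $x$ with exponents below $N=(2n)^{k+1}$. It only relabels wires, and it leaves the coefficients of $f$ in $\{0,\pm1\}$. Lemma~\ref{lem:toom} with $\epsilon=\frac1{k+1}$ gives the cost $O_k(n^{k+2}\Delta)$.

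\emph{Stage 3: translate by $\xi$.} This yields $f(z+\xi)G(z+\xi)=f(z+\xi)F(z)$. As in Stage 1, with $2n$ in place of $n$, the cost is $O_k(n^{k+2}\Delta)$. The outputs are the coefficients of the monomials of degree less than $n$ in each variable.

The total cost is $O_k(mn\Delta)$. Lemma~\ref{lem:share} now gives $e(p(\br))\le e(1)+O_k(n\Delta)=O_k(D\Delta)$.
\end{proof}

The constant does not depend on $U$ or on the dimension of the space in which $U$ takes values. This allows us to apply the lemma to entire codewords in Section~\ref{sec:ic}.

\section{Sum-Difference Exponents with $k+3$ Slopes}

Here we prove the conjecture of \cite{tao25}. The converse combines Lemma~\ref{lem:penalty} with a reduction to independent signals. The achievable scheme uses independent uniform signals on a common constellation.

\begin{theorem}
\label{thm:sd}
For every $k\ge0$ there are constants $c_k,C_k>0$ such that, for all $R=\{0,1,\infty,r_1,\ldots,r_k\}$ and $s\notin R$,
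\begin{equation}
2-\frac{C_k}{D(s;\br)}\le\SD(R;s)\le2-\frac{c_k}{D(s;\br)}.
\end{equation}
\end{theorem}

\subsection{Converse}

We may assume that $D=D(s;\br)$ is finite. Given $(X,Y)$, put
\begin{equation}
\mu=\max_{r\in R}H(X+rY),\qquad\delta=2\mu-H(X+sY).
\end{equation}
We must show that $\delta\ge c_k\mu/D$. Since $H(X),H(Y)\le\mu$ and $H(X,Y)\ge2\mu-\delta$, we have
\begin{equation}
0\le I(X;Y)\le\delta,\qquad \mu-\delta\le H(X|Y),\,H(Y|X)\le\mu. \label{eqn:near}
\end{equation}

As in \cite{tao10}, form a Markov chain $X_0\to Y_0\to X_1\to Y_1$ in which $(X_0,Y_0)$, $(X_1,Y_0)$ and $(X_1,Y_1)$ are all distributed as $(X,Y)$. Then
\begin{equation}
H(X_0,Y_0,X_1,Y_1)=H(X,Y)+H(X|Y)+H(Y|X)\ge4\mu-3\delta.
\end{equation}
Fix $r\in\{1,r_1,\ldots,r_k\}$, and note that
\begin{equation}
X_0+rY_1=(X_0+rY_0)-(X_1+rY_0)+(X_1+rY_1).
\end{equation}
Thus $X_0+rY_1$ is a function of the triple of terms on the right, whose entropy is at most $3\mu$. It is also a function of the pair $(X_0,Y_1)$, whose entropy is at most $2\mu$. Since $r\ne0$, the triple and the pair together determine the whole chain. Submodularity of entropy gives
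\begin{equation}
H(X_0+rY_1)\le3\mu+2\mu-(4\mu-3\delta)=\mu+3\delta. \label{eqn:bsg}
\end{equation}

Let $W=(Y_0,X_1)$. Conditioned on $W=w$, the variables $X_0$ and $Y_1$ are independent; call them $U_w$ and $V_w$. By \eqref{eqn:near} and \eqref{eqn:bsg}, the average of $d(U_w;-rV_w)$ over $w$ is at most $4\delta$. Hence
\begin{equation}
\delta_w=\sum_{r\in\{1,r_1,\ldots,r_k\}}d(U_w;-rV_w)\qquad\text{satisfies}\qquad\E[\delta_W]\le4(k+1)\delta.
\end{equation}
Let $e_w$ be the function $e$ defined with $U=U_w$. For each $r$ in the sum, the triangle inequality gives
\begin{equation}
e_w(r)\le d(U_w;-rV_w)+d(-rV_w;rU_w)\le2\delta_w. \label{eqn:ew}
\end{equation}
By Lemma~\ref{lem:penalty}, it follows that
\begin{equation}
d(U_w;-sV_w)\le e_w(s)+d(sU_w;-sV_w)=O_k(D\delta_w).
\end{equation}
Averaging over $w$ and using \eqref{eqn:near}, we obtain
\begin{equation}
H(X_0+sY_1|W)\le\mu+O_k(D\delta). \label{eqn:indep}
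\end{equation}

It remains to return to the dependent pair $(X_1,Y_1)$. Given $Y_0$, the variable $X_0$ is independent of $(X_1,Y_1)$. Therefore
\begin{align}
2\mu-\delta&=H(X_1+sY_1)\le H(X_1+sY_1|Y_0)+\delta \label{eqn:r1}\\
&\le\big[H(X_1-X_0|Y_0)-H(X_0|Y_0)\big]+H(X_0+sY_1|Y_0)+\delta \label{eqn:r2}\\
&\le\E[e_W(1)]+H(X_0+sY_1|W)+2\delta \label{eqn:r3}\\
&\le\mu+O_k(D\delta). \label{eqn:r4}
\end{align}
Here \eqref{eqn:r1} holds because $I(X_1,Y_1;Y_0)=I(X;Y)\le\delta$. Step \eqref{eqn:r2} is \eqref{eqn:triangle} conditioned on $Y_0$, with $(A,B,Z)=(X_1,-sY_1,X_0)$. For \eqref{eqn:r3}, the bracket equals $\E[e_W(1)]$, since $X_0$ and $X_1$ are conditionally i.i.d.\ given $Y_0$ and the law of $U_w$ depends only on the value of $Y_0$. In the same step we used
\begin{equation}
I(X_1;X_0+sY_1|Y_0)\le I(X_1;X_0,Y_1|Y_0)=I(X_1;Y_1|Y_0)\le I(X_1;Y_1)\le\delta,
\end{equation}
which follows from the Markov property. Finally, \eqref{eqn:r4} follows from \eqref{eqn:ew} and \eqref{eqn:indep}.

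Thus $\mu=O_k(D\delta)$, that is, $H(X+sY)\le(2-c_k/D)\mu$. This proves the upper bound.

\subsection{Achievable Scheme}

We need a constellation that grows little when combined with the gains $1,r_1,\ldots,r_k$, and that remains separable at the gain $s$. The parameter $\beta$ below is the number of signals to be aligned.

\begin{lemma}
\label{lem:constellation}
Let $\br\in\F^k$, let $\beta\ge3$ be odd, and let $D>2(k+\beta)$ be an integer. There are finite sets $\cA\subset\cA^+\subset\F$ with $0\in\cA=-\cA$ and $|\cA|\ge3$ such that:
\begin{enumerate}
\item[(i)] every sum of at most $\beta$ elements of $\cA\cup r_1\cA\cup\cdots\cup r_k\cA$ lies in $\cA^+$;
\item[(ii)] if $D(s;\br)\ge D$, $a,a'\in\cA^+$ and $a+sa'=0$, then $a'=0$;
\item[(iii)] $\log|\cA^+|\le(1+C/D)\log|\cA|$, where $C$ depends only on $k$ and $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $n\ge1$, define
\begin{equation}
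\cA_n=\Big\{\sum_{0\le j_0,\ldots,j_k<n}a_{j_0\cdots j_k}\,\beta^{j_0}r_1^{j_1}\cdots r_k^{j_k}\;:\;a_{j_0\cdots j_k}\in\Z,\ |a_{j_0\cdots j_k}|\le\tfrac{\beta-1}{2}\Big\}.
\end{equation}
By balanced expansion in base $\beta$, this is the set of values $p(\br)$, where $p$ has degree less than $n$ in each variable and integer coefficients of magnitude at most $(\beta^n-1)/2$. Hence (i) holds for $(\cA,\cA^+)=(\cA_n,\cA_{n+1})$ and any $n$.

Splitting the range of each exponent into two halves writes $\cA_{2n}$ as a sum of $2^{k+1}$ dilates of $\cA_n$. Consequently,
\begin{equation}
\log|\cA_{2n}|\le2^{k+1}\log|\cA_n|. \label{eqn:doubling}
\end{equation}
Let $n_0=\lfloor\frac{D-1}{2(k+\beta)}\rfloor$, so that $n_0\ge1$ and $n_0\ge\frac{D}{4(k+\beta)}$. By \eqref{eqn:doubling}, the ratios $\log|\cA_{n+1}|/\log|\cA_n|$ for $n_0\le n<2n_0$ have product at most $2^{k+1}$. One of them is therefore at most $2^{(k+1)/n_0}\le1+2^{k+1}/n_0$. We choose this $n$, which gives (iii).

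For (ii), suppose that $a'\ne0$. Since $a,a'\in\cA_{2n_0}$, the number $s=-a/a'$ is a ratio of polynomials in $\br$ of total degree at most $2n_0k$, with coefficients of magnitude at most $2^{2n_0\beta}$. Then $D(s;\br)\le2n_0(k+\beta)<D$, a contradiction.
\end{proof}

Apply the lemma with $\beta=3$ and $D=D(s;\br)$, and let $X,Y$ be independent and uniform on $\cA$. By (i), $H(X+rY)\le\log|\cA^+|$ for every $r\in R$. Since $\cA-\cA\subset\cA^+$, (ii) shows that $X+sY$ determines $(X,Y)$. Hence
\begin{equation}
\SD(R;s)\ge\frac{2\log|\cA|}{\log|\cA^+|}\ge2-\frac{2C}{D}.
\end{equation}
If $D(s;\br)\le2(k+3)$, the lower bound is trivial once $C_k\ge4(k+3)$. If $D(s;\br)=\infty$, we use the lemma with arbitrarily large $D$. This completes the proof of Theorem~\ref{thm:sd}.

\section{$K$-User Interference Channel with Rational Gains}
\label{sec:ic}

We now determine the order of the d.o.f.\ loss for the channel of Section~\ref{sec:model_ic}. The cross gains take the place of the slopes in $R$, and a direct gain takes the place of $s$.

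\begin{theorem}
\label{thm:ic}
For every $K\ge3$ there are constants $c_K,C_K>0$ such that every $K\times K$ matrix $\bH$ with nonzero rational entries satisfies
\begin{equation}
\frac K2-\frac{C_K}{D(\bH)}\le\DoF(\bH)\le\frac K2-\frac{c_K}{D(\bH)}.
\end{equation}
\end{theorem}

\subsection{Converse}

Let $P\ge1$, and take a code of length $n$ with rates $R_i$ and sufficiently small error probability. Boldface $\mathbf X_j$ and $\mathbf Y_i$ denote blocks of $n$ symbols. Quantize each input coordinatewise, and put
\begin{equation}
U_j=\lfloor\mathbf X_j\rfloor,\qquad T_i=\sum_{j\ne i}h_{ij}U_j,\qquad S_i=h_{ii}U_i+T_i,\qquad\rho_i=H(S_i)-H(T_i).
\end{equation}
The difference $\mathbf Y_i-S_i$ is the Gaussian noise plus a vector with bounded coordinates. Hence $I(W_i;\mathbf Y_i|S_i)\le\gamma_1n$, where $\gamma_1,\gamma_2,\gamma_3$ denote constants that depend only on $\bH$. Fano's inequality gives
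\begin{equation}
nR_i\le I(W_i;S_i)+\gamma_2n=\rho_i+\gamma_2n. \label{eqn:fano}
\end{equation}
Also, $S_i$ lies in a fixed rational multiple of $\Z^n$ and has second moment $O(nP)$, so
\begin{equation}
H(S_i)\le\ell:=\frac n2\log P+\gamma_3n.
\end{equation}
Independence of the inputs now gives, for $j\ne i$,
\begin{equation}
\rho_j\le H(U_j)\le H(T_i)\le\ell-\rho_i. \label{eqn:helper}
\end{equation}
This is the discrete form of the lemma on the role of a helper in \cite[Lemma 2]{xie_ulukus}.

Let $\delta=\frac K2\ell-\sum_i\rho_i$. Averaging $\rho_i+\rho_j\le\ell$ over pairs shows that $\delta\ge0$. Since $K-1\ge2$, it also shows that any $K-1$ of the $\rho_i$ sum to at most $\frac{K-1}{2}\ell$. Together with \eqref{eqn:helper}, this yields, for every $i$,
\begin{equation}
\rho_i\ge\frac\ell2-\delta,\qquad\Big|H(U_i)-\frac\ell2\Big|\le\delta,\qquad H(T_i)\le\frac\ell2+\delta. \label{eqn:half}
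\end{equation}

Write $A\approx B$ when $d(A;B)$ is at most an absolute constant times $\delta$. For distinct $i,j,l$, we have $H(h_{ij}U_j+h_{il}U_l)\le H(T_i)$, so \eqref{eqn:half} gives
\begin{equation}
d(h_{ij}U_j;-h_{il}U_l)\le2\delta.
\end{equation}
The triangle inequality gives $d(U_j;U_j)\le4\delta$, and \eqref{eqn:rules} gives $d(U_j;-U_j)\le8\delta$. Thus
\begin{equation}
h_{ij}U_j\approx\pm h_{il}U_l\qquad\text{for all }j,l\ne i. \label{eqn:aligned}
\end{equation}
We read \eqref{eqn:aligned} with the normalization \eqref{eqn:normal}. Receiver $1$ gives $U_j\approx U_3$ for $j\ge2$, and receiver $2$ gives $U_1\approx U_3$. Hence $U_j\approx U_1$ for all $j$. Every receiver has a cross gain equal to $1$, so $\pm h_{ij}U_j\approx U_1$ for all $i\ne j$. Defining $e$ with $U=U_1$, we conclude that $e(1)=O(\delta)$ and that $e(h_{ij})=O(\delta)$ for every cross gain.

Choose $i$ with $D(h_{ii};\br)=D(\bH)$, and any $j\ne i$. Then
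\begin{align}
\frac\ell2-\delta\le\rho_i&\le H(h_{ii}U_i+h_{ij}U_j)-H(U_j) \label{eqn:i1}\\
&\le d(h_{ii}U_i;-h_{ij}U_j)+\delta \label{eqn:i2}\\
&\le e(h_{ii})+O(\delta)=O_K\big(D(\bH)\delta\big), \label{eqn:i3}
\end{align}
where \eqref{eqn:i1} uses \eqref{eqn:kv}, \eqref{eqn:i2} uses \eqref{eqn:half}, and \eqref{eqn:i3} uses the triangle inequality and Lemma~\ref{lem:penalty}. Therefore $\delta\ge c_K\ell/D(\bH)$, and \eqref{eqn:fano} gives
\begin{equation}
\sum_{i=1}^KR_i\le\Big(\frac K2-\frac{c_K}{D(\bH)}\Big)\Big(\frac12\log P+\gamma_3\Big)+K\gamma_2.
\end{equation}
Dividing by $\frac12\log P$ and letting $P\to\infty$ proves the upper bound.

\subsection{Achievable Scheme}

Apply Lemma~\ref{lem:constellation} over $\Q$ with $\beta=2K-1$ and $D=D(\bH)$. If $D(\bH)$ is too small for the lemma, the lower bound is trivial for large $C_K$. Let $a_{\max}$ be the largest element of $\cA$. Fix $\epsilon\in(0,1)$, and put
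\begin{equation}
J=\Big\lfloor\frac{(1-\epsilon)\log P}{4\log|\cA^+|}\Big\rfloor,\qquad X_j=\frac{\sqrt P}{Ja_{\max}}\sum_{t=1}^J\theta_tV_{j,t}.
\end{equation}
The symbols $V_{j,t}$ are independent and uniform on $\cA$, and $\theta\in[0,1]^J$ is common to all transmitters. The power constraint holds because $|X_j|\le\sqrt P$.

Consider two choices of all the symbols that differ in $V_i=(V_{i,1},\ldots,V_{i,J})$. By (i), the noiseless outputs at receiver $i$ differ by $\frac{\sqrt P}{Ja_{\max}}\,\theta\cdot z$ for some $z\in(\cA^++h_{ii}\cA^+)^J$. By (ii), $z\ne0$. Over all receivers there are at most $K|\cA^+|^{2J}$ such vectors $z$. Their entries have a common denominator $b$ that does not depend on $P$.

If $\theta$ is uniform on $[0,1]^J$, then $\Pr[|\theta\cdot z|\le\eta]\le2b\eta$ for each of these vectors. By the union bound, we can fix a $\theta$ with $|\theta\cdot z|>(4bK|\cA^+|^{2J})^{-1}$ for all of them. Outputs belonging to different values of $V_i$ are then at distance at least
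\begin{equation}
\frac{P^{\epsilon/2}}{4bKJa_{\max}},
\end{equation}
which tends to infinity with $P$. Receiver $i$ therefore recovers $V_i$ from $Y_i$ with vanishing error probability. By Fano's inequality, $I(V_i;Y_i)\ge(1-o(1))J\log|\cA|$.

The rates $I(V_i;Y_i)$ are simultaneously achievable by random coding with interference treated as noise. Letting $P\to\infty$ and then $\epsilon\to0$, and using (iii), we obtain
\begin{equation}
\DoF(\bH)\ge\frac K2\cdot\frac{\log|\cA|}{\log|\cA^+|}\ge\frac K2-\frac{C_K}{D(\bH)}.
\end{equation}
This completes the proof of Theorem~\ref{thm:ic}.

\section{Conclusion}

For any fixed number of slopes, the sum-difference exponent falls short of $2$ by an amount of exact order $1/D$, as Tao conjectured. The same order governs the d.o.f.\ loss of fully connected interference channels with rational gains. Both converses rest on Lemma~\ref{lem:penalty}, which we obtained by reconstructing masked signals through a linear network and sharing the cost of the network among many signals. Our constants depend on the number of slopes or users, and we have not optimized them. In particular, the results do not decide the arithmetic Kakeya conjecture, which concerns an unbounded number of slopes.

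\appendix

\section{An Application to Sums of Dilates}

Let $\cA\subset\Z$ be finite and nonempty with $|\cA+\cA|\le\kappa|\cA|$, and let $\lambda_1,\ldots,\lambda_n$ be integers of magnitude at most $2^n$. Put $\mathcal S=\lambda_1\cA+\cdots+\lambda_n\cA$, where $\lambda\cA=\{\lambda a:a\in\cA\}$. Bukh \cite{bukh} proved $|\mathcal S|\le\kappa^{O(n^2)}|\cA|$ and asked whether the exponent can be $O(n)$. Bush and Zhao \cite{bush_zhao} obtained $O(n^2/\log n)$, which is the best exponent independent of $\kappa$ that we know of.

\begin{theorem}
For every $\epsilon>0$ there is a constant $C_\epsilon$ such that $|\mathcal S|\le\kappa^{C_\epsilon n^{1+\epsilon}}|\cA|$.
\end{theorem}

\begin{proof}
Let $U$ be uniform on $\cA$. Then $e(-1)\le\log\kappa$, and $e(1)\le2\log\kappa$ by \eqref{eqn:rules}. Choose a random $A\in\cA^n$ for which $S=\sum_i\lambda_iA_i$ is uniform on $\mathcal S$. Each $A_i+U_i$ lies in $\cA+\cA$, and adding an independent copy of $U$ to $S$ cannot lower its entropy. Hence
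\begin{equation}
\Lambda(A)\le n\log\kappa,\qquad\Lambda(S)\ge\log|\mathcal S|-\log|\cA|. \label{eqn:app}
\end{equation}
Binary expansion gives $S=\sum_{j=0}^n2^j(EA)_j$, where $E$ is an $(n+1)\times n$ matrix with entries in $\{0,\pm1\}$. Horner's rule computes $S$ from $EA$ at cost $O(n)e(1)$.

We use the following result on rectangular matrix multiplication \cite{lotti_romani}. For every $\eta>0$ there are integers $u\ge2$ and $v\ge1$ such that the product of a $u\times u$ matrix and a $u\times v$ matrix has a bilinear algorithm over $\Q$ with at most $u^{1+\eta}v$ multiplications. Take $\eta=\epsilon/2$, and rescale the algorithm so that its linear forms in the first matrix have integer coefficients.

Let $t$ be least with $u^t\ge n+1$, and pad $E$ with zeros to size $u^t\times u^t$. Take $v^t$ independent copies of $A$, padded with zeros, as the columns of the second matrix, and apply the algorithm recursively to blocks. At depth $j$ there are at most $(u^{1+\eta}v)^j$ subproblems. Each uses $O_\epsilon((uv)^{t-j})$ edges with weights in a fixed finite set of rationals. At depth $t$, each subproblem is a multiplication by an integer of magnitude $2^{O_\epsilon(t)}$. By \eqref{eqn:rational}, the total cost is $O_\epsilon\big(t(u^{1+\eta}v)^t\big)e(1)$.

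Leakage is additive over independent copies. Applying Lemma~\ref{lem:network} and dividing by $v^t$ gives
\begin{equation}
\Lambda(S)\le\Lambda(A)+O_\epsilon\big(n+tu^{(1+\eta)t}\big)e(1)=O_\epsilon(n^{1+\epsilon})\log\kappa.
\end{equation}
The theorem follows from \eqref{eqn:app}.
\end{proof}

\end{document}
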